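\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\PCSP}{PCSP}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cont}{cont}
\newcommand{\SAC}{\mathrm{SinglAC}}
\newcommand{\Mord}{\mathcal M_{\mathrm{ord}}}
\newcommand{\Ford}{\mathbb F_{\mathrm{ord}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Open question}
\newtheorem*{MainAgain}{Theorem~\ref{THMMain}}
\newtheorem*{CoverAgain}{Theorem~\ref{THMCover}}

\title{Singleton arc-consistency solves every promise CSP of bounded width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a promise constraint satisfaction problem over a finite template is solved by some level of local consistency if and only if it is solved by singleton arc-consistency. Hence palette totally symmetric polymorphisms characterize bounded width, the width hierarchy collapses, bounded width is decidable, and every promise problem of bounded width has a robust algorithm. For CSPs without a promise these facts are known, but their proofs rely on composing polymorphisms, which is impossible under a promise. Our proof uses Ramsey theory instead. We show that every finite intersection-closed set system has a cover that is locally acyclic, but over which every finite coloring descends to the original system. The cover is built from cosets in a nilpotent group and analyzed with Leibman's recurrence theorem. It also gives a short proof of the girth Ramsey theorem for graphs and a version of that theorem for arbitrary uniform hypergraphs.
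\end{abstract}

\section{Introduction}

\subsection{Promise Constraint Satisfaction Problem}

A \emph{PCSP template} is a pair $(\mathbb A,\mathbb B)$ of finite structures in a common finite relational signature with a homomorphism $\mathbb A\to\mathbb B$. An \emph{instance} of $\PCSP(\mathbb A,\mathbb B)$ is a finite structure $\mathbb X$, which has to be accepted if $\mathbb X\to\mathbb A$ and rejected if $\mathbb X\not\to\mathbb B$. The case $\mathbb A=\mathbb B$ is the usual $\CSP(\mathbb A)$. The decision algorithms we consider never reject an instance with $\mathbb X\to\mathbb A$. Such an algorithm therefore \emph{solves} $\PCSP(\mathbb A,\mathbb B)$ exactly when every instance it accepts maps to $\mathbb B$.

Zhuk \cite{Zhuk} proposed, as a long-term goal, to find one polynomial algorithm for all tractable promise problems. Hierarchies of algorithms are an obstacle to this goal. If different templates need higher and higher levels of a hierarchy, then no single level can replace it. We remove this obstacle for the most classical hierarchy, local consistency.

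\subsection{Local consistency and singleton arc-consistency}

The \emph{$k$-consistency algorithm} accepts an instance if it has a compatible family of partial solutions on sets of at most $k$ variables. A template has \emph{width $k$} if this algorithm solves its PCSP, and \emph{bounded width} if it has width $k$ for some $k$. \emph{Singleton arc-consistency}, denoted by $\SAC$, is much weaker. It only discards a value of a variable when arc-consistency refutes the instance in which the variable is fixed to this value.

For CSPs the power of these algorithms is well understood. Barto and Kozik \cite{BK14}, and independently Bulatov \cite{Bulatov}, characterized bounded width, settling a problem of Feder and Vardi \cite{FV}. Barto \cite{Barto} showed that the hierarchy collapses, and Kozik \cite{Kozik} that $\SAC$ is always sufficient. Barto and Kozik \cite{BK16} proved that bounded width gives robust algorithms. All these proofs use the algebra of polymorphisms.

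Polymorphisms of a promise template cannot be composed, and much less was known in this setting. Bounded width depends only on the polymorphism minion \cite{BBKO}. Atserias and Dalmau \cite{AD} asked for an analogue of the Barto--Kozik theorem and showed that weak near unanimity polymorphisms of all large arities are necessary but not sufficient. Further lower bounds were obtained by Ciardo and \v Zivn\'y \cite{CZ}. Barto, Hadek, and Zhuk \cite{BHZ} described each level by its own infinite minion, whose objects carry global information about an instance. At the bottom of the hierarchy, Zhuk \cite{Zhuk} characterized $\SAC$ by palette totally symmetric polymorphisms, which go back to \cite{CDG}.

\subsection{Main results}

The definitions needed for our main theorem are in Sections \ref{SECPrelim} and \ref{SECOrders}. An object of the minion $\Mord$ is a nonempty set together with a linear order of its subsets that extends inclusion.

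\begin{thm}\label{THMMain}
For every PCSP template $(\mathbb A,\mathbb B)$ the following are equivalent:
\begin{enumerate}
\item[(1)] $(\mathbb A,\mathbb B)$ has bounded width;
\item[(2)] $\SAC$ solves $\PCSP(\mathbb A,\mathbb B)$;
\item[(3)] every instance with a cycle-consistent reduction maps to $\mathbb B$;
\item[(4)] there is a minion homomorphism $\Mord\to\Pol(\mathbb A,\mathbb B)$;
\item[(5)] $\Pol(\mathbb A,\mathbb B)$ contains palette totally symmetric functions for all numbers and sizes of blocks.
\end{enumerate}
\end{thm}

The equivalence of (2) and (5) is due to Zhuk. The heart of this paper is the implication (1)$\Rightarrow$(4). Since $\Mord$ has finitely many objects of each arity, condition (4) can be tested.

\begin{cor}\label{CORDecidable}
It is decidable whether a PCSP template has bounded width. If it does, then it has width $\max(3,r)$, where $r$ is the largest arity of its relations, and for every instance $\mathbb X\to\mathbb A$ a homomorphism $\mathbb X\to\mathbb B$ can be found in polynomial time.
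\end{cor}

In contrast, solvability of a PCSP by BLP, by AIP, or by BLP+AIP is undecidable \cite{Larrauri}. Condition (4) is also convenient for rounding semidefinite programs. Robust algorithms for promise problems were known for particular families of polymorphisms \cite{BGS,BCGPZ}, and we obtain the promise version of the theorem of \cite{BK16}, with the same loss.

\begin{cor}\label{CORRobust}
Suppose $(\mathbb A,\mathbb B)$ has bounded width. Then there is a randomized polynomial algorithm with the following property. If some map $X\to A$ violates at most an $\varepsilon$-fraction of the constraints of $\mathbb X$, then the algorithm returns a map $X\to B$ whose expected fraction of violated constraints is $O\bigl(\log\log(1/\varepsilon)/\log(1/\varepsilon)\bigr)$ as $\varepsilon\to0$.
\end{cor}

Our second main result is the combinatorial theorem behind (1)$\Rightarrow$(4). Let $\mathcal P$ be a nonempty finite family of finite sets that is closed under intersection, and put $V=\bigcup\mathcal P$. A \emph{cover} of $\mathcal P$ consists of a possibly infinite set $Y$, a \emph{type map} $\tp\colon Y\to V$, and a family of subsets of $Y$, called \emph{cells}, whose union is $Y$, such that
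\begin{itemize}
\item $\tp$ maps every cell bijectively onto a member of $\mathcal P$;
\item if $e$ is a cell, $\rho\in\mathcal P$, and $\rho\subseteq\tp(e)$, then $e|_\rho:=\{y\in e\mid \tp(y)\in\rho\}$ is a cell;
\item the intersection of two cells is a cell.
\end{itemize}
The cover is \emph{$K$-acyclic} if for every $W\subseteq Y$ with $|W|\le K$ there is a finite tree, with a cell $e_u$ at each node $u$, such that
\begin{itemize}
\item for every cell $e$ the set $e\cap W$ is contained in some $e_u$;
\item for every $y\in W$ the nodes $u$ with $y\in e_u$ form a subtree.
\end{itemize}
The cover is \emph{Ramsey} if for every coloring $\chi$ of its cells with finitely many colors we can choose a cell $e_\tau$ of each type $\tau\in\mathcal P$ so that
\[
\chi(e_\tau|_\rho)=\chi(e_\rho)\qquad\text{for all }\rho\subseteq\tau\text{ in }\mathcal P.
\]
Thus the chosen cells need not fit together, but their colors do.

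\begin{thm}\label{THMCover}
For every $K\in\mathbb N$, every nonempty finite intersection-closed family of finite sets has a $K$-acyclic Ramsey cover.
\end{thm}

When the sets meet in at most one element, this is essentially the sparse incomparability lemma \cite{NR,FV}. For larger intersections, Otto \cite{Otto} constructed finite locally acyclic covers, without a Ramsey property. Hubi\v cka and Ne\v set\v ril \cite{HN} constructed Ramsey structures whose small parts map homomorphically to tree-like structures, but need not be tree-like themselves. Reiher and R\"odl \cite{RR} obtained both properties for edge colorings of graphs and linear hypergraphs in their girth Ramsey theorem. In Section \ref{SUBGirth} we derive from Theorem \ref{THMCover} a statement of this kind for all uniform hypergraphs.

\subsection{From bounded width to orders on subsets}

Let us explain why covers are needed. To prove (4) we must map a certain finite structure $\Ford(\mathbb A)$ to $\mathbb B$. This structure is usually not $k$-consistent. So we look for a $k$-consistent instance every finite coloring of which yields a coloring of $\Ford(\mathbb A)$.

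The standard tool is a sparse random instance, as in \cite{AD,CZ}. It works when long paths of constraints carry no information. In general, however, a constraint on $x$ and $y$ can force an equivalence $x\in U\Leftrightarrow y\in U'$. Such equivalences survive along paths of any length, and in a random instance they tie all copies of a variable together.

We therefore treat the statements ``$x\in U$'' as the basic objects and regard a constraint as a Boolean algebra of statements. Equivalent statements become equal. Every remaining implication moves strictly upward in a linear order, so a long path remembers only the statements common to all its constraints. The price is that constraints now overlap in whole subalgebras, and the colors of these overlaps have to be controlled. This is the role of Theorem \ref{THMCover}.

The elements of our cover are cosets in a group. Acyclicity asks for a group that resembles a free group, while the Ramsey property asks for multiple recurrence, which holds in nilpotent groups. We construct a nilpotent group that is free enough.

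\subsection{Structure of the paper}

Section \ref{SECPrelim} fixes notation and states the results we use. In Section \ref{SECOrders} we define $\Mord$ and prove its algorithmic consequences. Section \ref{SECGroup} constructs the group, and Section \ref{SECCovers} proves Theorem \ref{THMCover}. These two sections do not mention constraint satisfaction. Section \ref{SECWidth} completes the proof of Theorem \ref{THMMain}.

\section{Preliminaries}\label{SECPrelim}

We write $\mathbb N=\{1,2,\dots\}$ and $[n]=\{1,\dots,n\}$. All colorings have finitely many colors. Elements of an instance $\mathbb X$ are \emph{variables}, and a tuple $(x_1,\dots,x_n)\in R^{\mathbb X}$ is a \emph{constraint} $R(x_1,\dots,x_n)$. By $\pi_i$ we denote the projection of a relation to its $i$-th coordinate, and by $r$ the largest arity in the signature.

\textbf{Strategies.} A \emph{$k$-strategy} on a possibly infinite structure $\mathbb X$ is a nonempty family $\mathcal H$ of partial homomorphisms to $\mathbb A$, with domains of size at most $k$, that is closed under restriction and has the \emph{extension property}: if $f\in\mathcal H$, $|\dom f|<k$, and $x\in X$, then $f$ has an extension in $\mathcal H$ defined at $x$. The $k$-consistency algorithm accepts exactly the instances with a $k$-strategy.

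\textbf{Reductions.} A \emph{reduction} $D$ assigns a nonempty set $D_x\subseteq A$ to each variable. For a constraint $C=R(x_1,\dots,x_n)$ put $R_C=R^{\mathbb A}\cap(D_{x_1}\times\dots\times D_{x_n})$. The reduction is \emph{arc-consistent} if $\pi_i(R_C)=D_{x_i}$ for all $C$ and $i$. The algorithm $\SAC$ accepts exactly when there is a reduction $D$ such that for all $x$ and $a\in D_x$ some arc-consistent reduction $D^{x,a}$ contained in $D$ has $D^{x,a}_x=\{a\}$.

The \emph{implication digraph} of an arc-consistent reduction has nodes $(x,U)$ with $U\subseteq D_x$. It has an arc $(x,U)\to(x,U')$ whenever $U\subseteq U'$. For a constraint $C$ as above, it has an arc $(x_i,U)\to(x_j,U')$ whenever every $t\in R_C$ with $t_i\in U$ satisfies $t_j\in U'$. The reduction is \emph{cycle-consistent} if a directed path from $(x,U)$ to $(x,U')$ exists only when $U\subseteq U'$.

\textbf{Minions.} A \emph{minion} $\mathcal M$ assigns a set $\mathcal M^{(N)}$ to each finite set $N$, and a \emph{minor map} $f\mapsto f^\pi$ from $\mathcal M^{(N)}$ to $\mathcal M^{(N')}$ to each $\pi\colon N\to N'$, respecting identities and composition. Minion homomorphisms are families of maps that commute with minors. The homomorphisms $\mathbb A^N\to\mathbb B$ form the minion $\Pol(\mathbb A,\mathbb B)$. The \emph{free structure} $\mathbb F_{\mathcal M}(\mathbb A)$ has domain $\mathcal M^{(A)}$, and its $n$-ary relation $R$ consists of the tuples $(f^{\pi_1},\dots,f^{\pi_n})$ with $f\in\mathcal M^{(R^{\mathbb A})}$.

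\begin{lem}[Lemma 4.4 in \cite{BBKO}; see also Lemma 5.1 in \cite{Zhuk}]\label{LEMFree}
$\mathcal M\to\Pol(\mathbb A,\mathbb B)$ if and only if $\mathbb F_{\mathcal M}(\mathbb A)\to\mathbb B$.
\end{lem}

\textbf{Palette functions.} Split the arguments of a function into blocks. A tuple is \emph{palette} if each value occurring in it is the only value in some block. The function is \emph{palette totally symmetric} if it agrees on any two palette tuples whose corresponding blocks have the same sets of values.

\begin{thm}[Theorem 3.5 in \cite{Zhuk}]\label{THMZhuk}
Conditions (2) and (5) of Theorem \ref{THMMain} are equivalent.
\end{thm}

\textbf{Two Ramsey theorems.} An \emph{ordered algebra} is a finite algebra in a finite signature with an arbitrary linear order on its elements. Isomorphisms and embeddings have to preserve the order.

\begin{thm}[Theorem 2.19 in \cite{HN}]\label{THMHN}
For every ordered algebra $\mathbf C$ and $c\in\mathbb N$ there is an ordered algebra $\mathbf U$ such that for every $c$-coloring of the subalgebras of $\mathbf U$ there is a copy of $\mathbf C$ in $\mathbf U$ in which isomorphic subalgebras have the same color.
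\end{thm}

The theorem is stated in \cite{HN} for one isomorphism type of subalgebras at a time, and the form above follows by iteration. Operations may be partial in \cite{HN}, but completing those of $\mathbf U$ arbitrarily destroys no copy of a total algebra.

\begin{thm}[Leibman \cite{Leibman}; see also \cite{BL}]\label{THMLeibman}
Suppose a nilpotent group $H$ acts by homeomorphisms on a compact metric space $(\Omega,d)$, and each of the maps $q_1,\dots,q_\ell\colon\mathbb Z\to H$ has the form $n\mapsto h_1^{p_1(n)}\cdots h_t^{p_t(n)}$ with $h_i\in H$, $p_i\in\mathbb Z[n]$, and $p_i(0)=0$. Then for every $\varepsilon>0$ there are $\omega\in\Omega$ and $n\in\mathbb N$ such that $d(q_j(n)\omega,\omega)<\varepsilon$ for all $j$.
\end{thm}

\section{The minion of orders}\label{SECOrders}

\subsection{Definition and cycle-consistency}

Let $\Mord^{(N)}$ be the set of pairs $(S,<)$, where $\varnothing\ne S\subseteq N$ and $<$ is a linear order on $2^S$ extending proper inclusion. The minor of $(S,<)$ under $\pi$ is $(\pi(S),<')$, where
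\[
U<'U'\quad\Longleftrightarrow\quad \pi^{-1}(U)\cap S<\pi^{-1}(U')\cap S.
\]
We write $\Ford(\mathbb A)$ for the free structure of this minion. The idea of comparing subsets of domains comes from the Prague instances of \cite{BK14,BK16}.

For example, let $R$ be the relation 1-in-3, and take any linear order on $2^R$ in which smaller sets come first. Its three minors under $\pi_1,\pi_2,\pi_3$ coincide, so the free structure has a constant tuple. Hence Theorem \ref{THMMain} recovers the fact from \cite{AD} that 1-in-3 versus not-all-equal has unbounded width.

\begin{lem}\label{LEMCompare}
Suppose $\mathbb X$ is an instance.
\begin{enumerate}
\item[(a)] If $\SAC$ accepts $\mathbb X$, or $\mathbb X$ has a $\max(3,r)$-strategy, then $\mathbb X$ has a cycle-consistent reduction.
\item[(b)] If $\mathbb X$ has an $(r+1)$-strategy, then $\SAC$ accepts $\mathbb X$.
\end{enumerate}
\end{lem}

\begin{proof}
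(a) A reduction $D$ witnessing acceptance by $\SAC$ is the union of the reductions $D^{x,a}$, so it is arc-consistent. Consider a path from $(x,U)$ to $(x,U')$, and let $a\in U$. By induction along the path, every node $(y,U'')$ on it satisfies $U''\cap D^{x,a}_y\neq\varnothing$. Hence $a\in U'$.

Given a $\max(3,r)$-strategy $\mathcal H$, let $D_x$ be the set of values that its members take at $x$. This reduction is arc-consistent. For a path and a value $a$ as above, we show that every node $(y,U'')$ on the path has some $f\in\mathcal H$ with $f(x)=a$ and $f(y)\in U''$. To follow an arc that comes from a constraint and leads to a variable $z$, restrict $f$ to $\{x,y\}$ and extend it to $z$. Its restriction to $\{y,z\}$ extends to the whole constraint, so $f(z)$ lies in the required set. At the last node we get $a\in U'$.

(b) Define $D$ from the strategy in the same way, and let $D^{x,a}_y$ be the set of values $f(y)$ over all members $f$ defined at $x$ and $y$ with $f(x)=a$. A member with domain $\{x,y\}$ extends to any constraint containing $y$, so $D^{x,a}$ is arc-consistent.
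\end{proof}

\begin{lem}\label{LEMToFree}
Suppose $\mathbb X$ has a cycle-consistent reduction $D$. Then $\mathbb X\to\Ford(\mathbb A)$, and for fixed $\mathbb A$ such a homomorphism can be computed from $D$ in polynomial time.
\end{lem}

\begin{proof}
Number the strong components of the implication digraph in a topological order, and let $w(x,U)$ be the number of the component of $(x,U)$. By cycle-consistency $w(x,\cdot)$ is injective on $2^{D_x}$, and it increases with inclusion. So it defines an object $o_x=(D_x,<)$ of $\Mord^{(A)}$.

For a constraint $C=R(x_1,\dots,x_n)$ and $Q\subseteq R_C$ put
\[
w_C(Q)=\max\{w(x_i,U)\mid i\in[n],\ U\subseteq D_{x_i},\ \pi_i^{-1}(U)\cap R_C\subseteq Q\}.
\]
If $Q=\pi_j^{-1}(U')\cap R_C$, then every node in this maximum has an arc to $(x_j,U')$, and therefore $w_C(Q)=w(x_j,U')$. Order $2^{R_C}$ by $w_C$, breaking ties first by size and then arbitrarily. As $w_C$ is monotone, this gives an object of $\Mord^{(R^{\mathbb A})}$. Its minors are $o_{x_1},\dots,o_{x_n}$.
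\end{proof}

\subsection{A robust algorithm}

The rounding below adapts the choice of a random scale from \cite{BK16}.

\begin{lem}\label{LEMRobust}
Suppose $\Ford(\mathbb A)\to\mathbb B$. Then there is an algorithm as in Corollary \ref{CORRobust}.
\end{lem}

\begin{proof}
It is enough to find a map to $\Ford(\mathbb A)$ that violates few constraints. If $\SAC$ accepts, Lemmas \ref{LEMCompare} and \ref{LEMToFree} give a homomorphism. Otherwise $\varepsilon\ge1/q$, where $q$ is the number of constraints.

The basic semidefinite relaxation has vectors $v_{x,a}$ and, for every constraint $C=R(x_1,\dots,x_n)$, pairwise orthogonal vectors $v_{C,t}$ ($t\in A^n$). The latter sum to a common unit vector and satisfy $v_{x_i,a}=\sum_{t_i=a}v_{C,t}$. Call the squared length of a vector its \emph{weight}. We minimize the average over $C$ of the total weight of the tuples outside $R^{\mathbb A}$. The optimum is at most $\varepsilon$. Solve the program within additive error $1/q$, and let $\delta\le2\varepsilon$ be the maximum of $1/q$ and the value found. We may assume that $\delta$ is small. Implied constants below depend only on $\mathbb A$.

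Put $\Lambda=\log^4(1/\delta)$ and $J=\lfloor\log(1/\delta)/(2\log\Lambda)\rfloor$. Choose $j\in[J]$ uniformly, and let $\eta=\Lambda^{-j}\ge\sqrt\delta$ and $\theta=\sqrt\Lambda\,\eta$. A constraint is \emph{regular} if none of its tuples has weight in $(\eta,\Lambda\eta]$ and all its tuples outside $R^{\mathbb A}$ have weight at most $\eta$. The intervals for different $j$ are disjoint, so by Markov's inequality the expected fraction of irregular constraints is $O(1/J+\sqrt\delta)$. Let $S_x$ and $S_C$ be the sets of values and of tuples whose weight exceeds $\theta$. For regular $C$ we have $\varnothing\ne S_C\subseteq R^{\mathbb A}$ and $\pi_i(S_C)=S_{x_i}$, because $\sqrt\Lambda>|A|^r$.

Choose independently a standard Gaussian vector $g$ and uniform $\xi_1,\xi_2\in[0,1]$. If the vectors of a subset of $S_x$ or $S_C$ sum to $v$, give this subset the \emph{key}
\[
\bigl(\lfloor \|v\|^2/\theta+\xi_1\rfloor,\ \lfloor\langle v,g\rangle/\sqrt\theta+\xi_2\rfloor\bigr),
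\]
and compare keys lexicographically. Let $C$ be regular.
\begin{itemize}
\item Adding a tuple to a subset of $S_C$ adds more than $\theta$ to its weight, so keys strictly increase with inclusion.
\item Different subsets of $S_C$ have vectors at distance at least $\sqrt{\Lambda\eta}$, so their keys coincide with probability $O(\Lambda^{-1/4})$.
\item The vector of $U\subseteq S_{x_i}$ is the vector of $\pi_i^{-1}(U)\cap S_C$ plus an orthogonal vector of weight $O(\eta)$. So the two keys differ with probability $O(\Lambda^{-1/4})$.
\end{itemize}
Hence, with probability $1-O(\Lambda^{-1/4})$, the keys on $2^{S_C}$ define an object of $\Mord^{(R^{\mathbb A})}$ whose minors are defined by the keys on the sets $2^{S_{x_i}}$. Map each variable to the object defined by its keys, or to any object if they define none. The expected fraction of violated constraints is $O(1/J+\sqrt\delta+\Lambda^{-1/4})=O(1/J)$, as required.
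\end{proof}

\section{A nilpotent group without short coset cycles}\label{SECGroup}

Throughout this section $m\ge1$ and $K\ge3$ are fixed, $F$ is the free group on $x_1,\dots,x_m$, and $F_\alpha$ is generated by the $x_i$ with $i\in\alpha$. Finite groups without short cycles of cosets were built by Januszkiewicz and \'Swi\k atkowski \cite{JS} and by Otto \cite{Otto}. We need a nilpotent group with free abelianization. Its coordinates will be iterated sums indexed by trees, in the spirit of the Magnus expansion and of Butcher's group \cite{Butcher}. The gluing in Lemma \ref{LEMLift} is modeled on Otto's chains of cosets.

\subsection{Patterns}

A \emph{pattern} is a nonempty finite tree $T$ with oriented edges and with a \emph{letter} from $[m]$ at each node, such that
\[
\text{every subtree with exactly $j$ different letters has at most $K^{j-1}$ nodes.}
\]
In particular, adjacent nodes have different letters, and there are finitely many patterns. Subtrees and reorientations of patterns are patterns. The \emph{size} $|T|$ is the number of nodes. A map $\varphi\colon T\to[n]$ is \emph{monotone} if $\varphi(u)\le\varphi(v)$ for every arc $u\to v$.

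For a word $w=x_{i_1}^{a_1}\cdots x_{i_n}^{a_n}$ with integer exponents put
\[
T(w)=\sum_\varphi\ \prod_{v\in T}a_{\varphi(v)},
\]
where $\varphi$ runs over the monotone maps $T\to[n]$ such that every node $v$ has the letter $i_{\varphi(v)}$. Nodes sent to the same position are not adjacent. So if $x_i^{a+b}$ is replaced by $x_i^ax_i^b$, they choose between the two new positions independently, and $T(w)$ does not change. Deleting $x_i^0$ does not change it either. Thus $T$ is a function on $F$, and $T(1)=0$.

Grouping the terms by the factor that receives each node gives
\begin{equation}\label{EQProduct}
T(g_1\cdots g_n)=\sum_{\substack{\varphi\colon T\to[n]\\ \text{monotone}}}\ \prod_{j=1}^n\ \prod_{\substack{U\text{ a component}\\ \text{of }\varphi^{-1}(j)}}U(g_j).
\end{equation}
Suppose $T'$ is obtained from $T$ by reversing an arc, and $T_1,T_2$ are the two sides of this arc. The ends of the arc never share a position, so
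\begin{equation}\label{EQReverse}
T(g)+T'(g)=T_1(g)\,T_2(g).
\end{equation}

By \eqref{EQProduct}, agreeing on all patterns is a congruence on $F$. Let $G$ be the quotient group, and let $G_\alpha$ be the image of $F_\alpha$. Agreeing on all patterns of size less than $d$ is also a congruence, so
\[
G^{(d)}=\{g\in G\mid T(g)=0\text{ whenever }|T|<d\}
\]
is a normal subgroup. We have $G^{(1)}=G$, and $G^{(d)}$ is trivial for large $d$. By \eqref{EQProduct},
\begin{equation}\label{EQAdditive}
T(gh)=T(g)+T(h)=T(hg)\qquad\text{if } g\in G^{(d)},\ h\in G^{(d')},\ |T|<d+d'.
\end{equation}
Hence $[G^{(d)},G^{(d')}]\subseteq G^{(d+d')}$, and $G$ is nilpotent.

Let $r_\alpha$ erase all generators outside $\alpha$. Then $T(r_\alpha(g))$ equals $T(g)$ if all letters of $T$ are in $\alpha$, and equals $0$ otherwise. So $r_\alpha$ is a well-defined retraction of $G$ onto $G_\alpha$ that preserves each $G^{(d)}$. Let $\cont(g)$ be the set of letters occurring in patterns $T$ with $T(g)\ne0$. It follows that
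\begin{equation}\label{EQContent}
g\in G_\alpha\iff\cont(g)\subseteq\alpha,\qquad\text{and so}\qquad G_\alpha\cap G_\beta=G_{\alpha\cap\beta}.
\end{equation}

\subsection{Lifting short relations}

For $\beta,\gamma\subseteq[m]$, a \emph{$(\beta,\gamma)$-path} in a pattern is a directed path, possibly with one node, whose first letter is not in $\beta$ and whose last letter is not in $\gamma$.

\begin{lem}\label{LEMWitness}
Suppose $g\in G_\alpha$ and $g\notin G_{\alpha\cap\beta}\,G_{\alpha\cap\gamma}$. Then some pattern $T$ with $T(g)\neq0$ contains a $(\beta,\gamma)$-path.
\end{lem}

\begin{proof}
Write $g=bhc$ with $b\in G_{\alpha\cap\beta}$, $c\in G_{\alpha\cap\gamma}$, and $h\in G_\alpha\cap G^{(d)}$, where $d$ is as large as possible. The maximum exists because $h$ cannot be $1$.

Assume that every pattern of size $d$ that does not vanish at $h$ has all its letters in $\beta$ or all its letters in $\gamma$. Put $h'=r_\beta(h)^{-1}h$ and $h''=h'\,r_\gamma(h')^{-1}$. By \eqref{EQAdditive}, the first step cancels the patterns of size $d$ with letters in $\beta$, and the second step cancels the remaining ones. So $h''\in G^{(d+1)}$, and $g=(b\,r_\beta(h))\,h''\,(r_\gamma(h')\,c)$ contradicts the choice of $d$.

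Hence some pattern $T$ of size $d$ with $T(h)\ne0$ has a node $u$ with letter outside $\beta$ and a node $v$ with letter outside $\gamma$. By \eqref{EQReverse}, reversing an arc changes only the sign of $T(h)$. So we may assume that the path from $u$ to $v$ is directed.

Expand $T(bhc)$ by \eqref{EQProduct}. In a nonzero term $\varphi(u)\ne1$, $\varphi(v)\neq3$, and $\varphi(u)\le\varphi(v)$, so $\varphi(u)=2$. The component of $u$ in $\varphi^{-1}(2)$ does not vanish at $h$, so it has at least $d$ nodes and equals $T$. Therefore $T(g)=T(h)\neq0$.
\end{proof}

\begin{lem}\label{LEMLift}
Suppose $n\le K$, $g_i\in G_{\alpha_i}$ for $i\in[n]$, and $g_1\cdots g_n=1$. Then the $g_i$ have preimages $f_i\in F_{\alpha_i}$ with $f_1\cdots f_n=1$.
\end{lem}

\begin{proof}
Put $\alpha_0=\alpha_{n+1}=\varnothing$. First we show that
\begin{equation}\label{EQSplit}
g_i\in G_{\alpha_{i-1}\cap\alpha_i}\,G_{\alpha_i\cap\alpha_{i+1}}\quad\text{for some } i.
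\end{equation}
Otherwise, by Lemma \ref{LEMWitness}, for each $i$ we can choose a smallest pattern $T_i$ that does not vanish at $g_i$ and contains an $(\alpha_{i-1},\alpha_{i+1})$-path. Let such a path go from $u_i$ to $v_i$. All letters of $T_i$ are in $\alpha_i$. Join disjoint copies of $T_1,\dots,T_n$ into a tree $T$ by the arcs $v_i\to u_{i+1}$.

We check that $T$ is a pattern. Consider a subtree $U$ with $j$ letters that is not contained in one $T_i$. If $U$ meets $T_i$, then it contains $v_{i-1}$ or $u_{i+1}$, and the letters of these nodes are not in $\alpha_i$. So the subtree $U\cap T_i$ has at most $j-1$ letters and at most $K^{j-2}$ nodes. Summing over $i$ gives $|U|\le K^{j-1}$.

Consider a nonzero term in the expansion \eqref{EQProduct} of $T(g_1\cdots g_n)$. The letter of each node $v$ lies in $\alpha_{\varphi(v)}$, so $\varphi(u_{i+1})\neq i$ and $\varphi(v_i)\ne i+1$. We also have
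\[
1\le\varphi(u_1)\le\varphi(v_1)\le\varphi(u_2)\le\dots\le\varphi(v_n)\le n.
\]
Induction from the left gives $\varphi(u_i)\ge i$, and induction from the right gives $\varphi(v_i)\le i$. Thus the path from $u_i$ to $v_i$ is sent to $i$. Its component in $\varphi^{-1}(i)$ contains neither $v_{i-1}$ nor $u_{i+1}$, so it is a subtree of $T_i$. It does not vanish at $g_i$, so by minimality it is $T_i$. Hence there is exactly one nonzero term, and
\[
0=T(1)=T(g_1\cdots g_n)=T_1(g_1)\cdots T_n(g_n)\ne0.
\]
This contradiction proves \eqref{EQSplit}.

Now use induction on $n$, the case $n=1$ being trivial. Write $g_i=bc$ as in \eqref{EQSplit}, and take preimages $\tilde b\in F_{\alpha_{i-1}\cap\alpha_i}$ and $\tilde c\in F_{\alpha_i\cap\alpha_{i+1}}$. Delete $g_i$ and replace its neighbors by $g_{i-1}b$ and $cg_{i+1}$. If a neighbor is missing, the corresponding $\tilde b$ or $\tilde c$ is $1$. The shorter relation has a lift $(f'_j)_{j\neq i}$. Put $f_{i-1}=f'_{i-1}\tilde b^{-1}$, $f_i=\tilde b\tilde c$, $f_{i+1}=\tilde c^{-1}f'_{i+1}$, and $f_j=f_j'$ otherwise.
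\end{proof}

By a \emph{coset} we mean a set $hG_\alpha$ with $h\in G$ and $\alpha\subseteq[m]$.

\begin{cor}\label{CORCosets}
\begin{enumerate}
\item[(a)] Finitely many pairwise intersecting cosets have a common element.
\item[(b)] If $4\le n\le K$, and consecutive members of a cyclic sequence of $n$ cosets intersect, then two nonconsecutive members intersect.
\end{enumerate}
\end{cor}

\begin{proof}
Let $c_1,\dots,c_n$, where $3\le n\le K$, be cosets of $G_{\alpha_1},\dots,G_{\alpha_n}$, and let $h_i\in c_i\cap c_{i+1}$, with indices modulo $n$. Lift the elements $h_{i-1}^{-1}h_i\in G_{\alpha_i}$ to $f_i$ by Lemma \ref{LEMLift}. The sets $f_1\cdots f_{i-1}F_{\alpha_i}$ span subtrees of the Cayley tree of $F$, and cyclically consecutive ones intersect. The quotient map followed by left multiplication by $h_0$ sends them onto the $c_i$.

Three pairwise intersecting subtrees have a common node, and the intersection graph of subtrees of a tree is chordal. This gives (b), and (a) for three cosets. For more cosets, replace two of them by their intersection, which is a coset by \eqref{EQContent}, and use induction.
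\end{proof}

\subsection{Sets with empty intersection}

Let $\sigma_i$ be the one-node pattern with letter $i$. Thus $\sigma_i(g)$ is the exponent sum of $x_i$ in $g$.

\begin{lem}\label{LEMZ}
There are sets $Z_1,\dots,Z_m\subseteq G$ and a subgroup $\Gamma\le G$ such that
\begin{enumerate}
\item[(a)] $Z_i\,G_{[m]\setminus\{i\}}=Z_i$ for every $i$;
\item[(b)] $Z_1\cap\dots\cap Z_m=\varnothing$;
\item[(c)] if $P\subsetneq[m]$, $g\in G_P$, and $\sigma_i(g)\neq0$, then $\Gamma g\subseteq Z_i$;
\item[(d)] if $P\subsetneq[m]$, $g\in G_P$, and $\sigma_i(g)=0$ for all $i$, then $g\in\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $I_i$ be the star with letter $i$ at the center, one leaf for each other letter, and all arcs directed to the center. Its letters are distinct, so it is a pattern. When a word is read from left to right, $I_i$ adds up the changes of the product $\sigma_1\cdots\sigma_m$ caused by the powers of $x_i$. Hence
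\begin{equation}\label{EQStars}
I_1(g)+\dots+I_m(g)=\sigma_1(g)\cdots\sigma_m(g).
\end{equation}
Put
\[
Z_i=\{g\mid\sigma_i(g)\ne0,\ I_i(g)=0\},\qquad \Gamma=\{g\mid\sigma_i(g)=I_i(g)=0\text{ for all }i\}.
\]
Appending a generator other than $x_i$ changes neither $\sigma_i$ nor $I_i$, which gives (a). Equation \eqref{EQStars} gives (b). If all $\sigma_j(h)$ vanish, then $I_i(hg)=I_i(h)+I_i(g)$. So $\Gamma$ is a subgroup and $\Gamma Z_i=Z_i$. Finally, each $I_i$ contains all letters and therefore vanishes on $G_P$ for $P\subsetneq[m]$. This gives (c) and (d).
\end{proof}

\section{Acyclic Ramsey covers}\label{SECCovers}

\subsection{Recurrence with parameters}

For a nilpotent group $H$, let $H[s_1,\dots,s_m]$ be the group of maps $\mathbb Z^m\to H$ generated, under pointwise multiplication, by the maps $s\mapsto h^{p(s)}$ with $h\in H$ and $p\in\mathbb Z[s_1,\dots,s_m]$. It contains the constant maps. It is nilpotent, being a subgroup of a power of $H$.

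\begin{lem}\label{LEMColorLeibman}
Suppose $H$ is nilpotent, $\chi$ is a coloring of $H$, and $q_1,\dots,q_\ell\in H[s_1]$. Then there are $g\in H$ and $n\in\mathbb N$ with $\chi(gq_j(n))=\chi(gq_j(0))$ for all $j$.
\end{lem}

\begin{proof}
We may assume that $H$ is finitely generated. It acts on its colorings by $(h\omega)(g)=\omega(h^{-1}g)$. Let $\Omega$ be the closure of the orbit of $\chi$ in the product topology. The maps $n\mapsto q_j(0)q_j(n)^{-1}$ have the form required in Theorem \ref{THMLeibman}, since constant factors can be collected at one end by conjugating the other factors. For small $\varepsilon$ that theorem gives $\omega\in\Omega$ and $n$ such that $q_j(0)q_j(n)^{-1}\omega$ and $\omega$ agree at $q_j(0)$. This means that $\omega(q_j(n))=\omega(q_j(0))$. On these finitely many elements $\omega$ agrees with a left translate of $\chi$.
\end{proof}

In the next lemma the colorings may depend on some of the parameters that we are looking for. We choose the parameters one at a time, starting from the last, as in Shelah's proof of the Hales--Jewett theorem \cite{Shelah}. For $P\subseteq[m]$ let $s^P$ be obtained from $s\in\mathbb Z^m$ by replacing the coordinates outside $P$ with zeros.

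\begin{lem}\label{LEMRecurrence}
Suppose $H$ is nilpotent and $J$ is finite. For every $j\in J$ let $P_j\subseteq[m]$, $t_j\in H[s_1,\dots,s_m]$, and $\chi_j\colon H\times\mathbb Z^m\to[c]$. Then there are $g\in H$ and $s\in\mathbb N^m$ such that
\[
\chi_j\bigl(g\,t_j(s),\,s^{P_j}\bigr)=\chi_j\bigl(g\,t_j(s^{P_j}),\,s^{P_j}\bigr)\qquad\text{for all }j\in J.
\]
\end{lem}

\begin{proof}
We use induction on $m$, for all nilpotent groups at once. The case $m=0$ is trivial. Let $H'=H[s_m]$ and $P'_j=P_j\setminus\{m\}$. For $z\in\mathbb Z^{m-1}$ write $z_j$ for $z^{P_j'}$, and define $t'_j\in H'[s_1,\dots,s_{m-1}]$ by
\[
t'_j(z)(n)=\begin{cases}t_j(z,n),&\text{if } m\in P_j,\\ t_j(z,0),&\text{if } m\notin P_j.\end{cases}
\]
By the inductive assumption, for any colorings $\chi'_j\colon H'\times\mathbb Z^{m-1}\to[c]$ there is $(q,z)\in H'\times\mathbb N^{m-1}$ with
\begin{equation}\label{EQInductive}
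\chi'_j\bigl(q\,t'_j(z),z_j\bigr)=\chi'_j\bigl(q\,t'_j(z_j),z_j\bigr)\qquad\text{for all }j.
\end{equation}
For fixed $(q,z)$ this is an open condition on $(\chi'_j)_{j\in J}$. By compactness there is a finite set $\Phi\subseteq H'\times\mathbb N^{m-1}$ that contains a suitable pair for every choice of the colorings.

Color $h\in H$ by the list of the values $\chi_j(h,(z_j,0))$, over all $(q,z)\in\Phi$ and all $j$ with $m\notin P_j$. For each such $(q,z)$ and $j$, the two maps $n\mapsto q(n)t_j(z,n)$ and $n\mapsto q(n)t_j(z,0)$ agree at $0$. Applying Lemma \ref{LEMColorLeibman} to all these maps, we get $g_0\in H$ and $n\in\mathbb N$ such that
\begin{equation}\label{EQLast}
\chi_j\bigl(g_0q(n)t_j(z,n),(z_j,0)\bigr)=\chi_j\bigl(g_0q(n)t_j(z,0),(z_j,0)\bigr)
\end{equation}
whenever $(q,z)\in\Phi$ and $m\notin P_j$.

Now put $\chi'_j(q,z)=\chi_j\bigl(g_0q(n),(z,n)^{P_j}\bigr)$ and choose $(q,z)\in\Phi$ satisfying \eqref{EQInductive}. Let $g=g_0q(n)$ and $s=(z,n)$. If $m\in P_j$, the required equality is \eqref{EQInductive}. If $m\notin P_j$, it is \eqref{EQLast} followed by \eqref{EQInductive}.
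\end{proof}

We apply this to the group $G$ and the sets $Z_i$ from Section \ref{SECGroup}.

\begin{lem}\label{LEMChambers}
Suppose that for every $P\subsetneq[m]$ we have a coloring $\chi_P$ of $G$ that is constant on each coset $hG_{[m]\setminus P}$. Then there are elements $h_P\in G$, for $P\subsetneq[m]$, such that $h_P\in Z_i$ for all $i\in P$, and $\chi_P(h_Q)=\chi_P(h_P)$ whenever $P\subseteq Q\subsetneq[m]$.
\end{lem}

\begin{proof}
Let $u_P(s)=\prod_{i\in P}x_i^{s_i}$, with the factors in increasing order of $i$. For $P\subseteq Q\subsetneq[m]$ put
\[
t_{P,Q}(s)=u_Q(s)\,u_{Q\setminus P}(s)^{-1}\,u_P(s)^{-1}.
\]
Then $t_{P,Q}(s^P)=1$, and $t_{P,Q}(s)\in\Gamma$ by Lemma \ref{LEMZ}(d). A choice of representatives of the left cosets of $\Gamma$ gives a map $\lambda\colon G\to\Gamma$ with $\lambda(g\gamma)=\lambda(g)\gamma$ for all $\gamma\in\Gamma$.

Apply Lemma \ref{LEMRecurrence}, where the index $(P,Q)$ has the set $P$, the map $t_{P,Q}$, and the coloring $(g,s)\mapsto\chi_P(\lambda(g)u_P(s))$. Since $u_P(s^P)=u_P(s)$, we get $\gamma=\lambda(g)\in\Gamma$ and $s\in\mathbb N^m$ with
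\[
\chi_P\bigl(\gamma\,t_{P,Q}(s)\,u_P(s)\bigr)=\chi_P\bigl(\gamma\,u_P(s)\bigr)\qquad\text{for all }P\subseteq Q\subsetneq[m].
\]
Put $h_P=\gamma\,u_P(s)$. By Lemma \ref{LEMZ}(c), $h_P\in Z_i$ for $i\in P$. The argument on the left is $h_Q\,u_{Q\setminus P}(s)^{-1}\in h_QG_{[m]\setminus P}$, so the left side equals $\chi_P(h_Q)$.
\end{proof}

\subsection{Construction of the cover}

\begin{CoverAgain}
For every $K\in\mathbb N$, every nonempty finite intersection-closed family of finite sets has a $K$-acyclic Ramsey cover.
\end{CoverAgain}

\begin{proof}
Let the family be $\mathcal P=\{\kappa_1,\dots,\kappa_m\}$, with union $V$. We may assume $K\ge3$. Take $G$ and $Z_1,\dots,Z_m$ from Section \ref{SECGroup}. For $a\in V$ put $P_a=\{i\mid a\notin\kappa_i\}$ and $H_a=G_{[m]\setminus P_a}$. Let
\[
Y=\{(a,hH_a)\mid a\in V,\ h\in G,\ h\in Z_i\text{ for all }i\in P_a\},\qquad\tp(a,hH_a)=a.
\]
By Lemma \ref{LEMZ}(a), the condition on $h$ depends only on the coset $hH_a$.

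For $h\in G$ let $e(h)$ be the set of elements of $Y$ whose coset contains $h$. The map $\tp$ is injective on $e(h)$, and
\[
\tp(e(h))=\bigcap_{i\colon h\notin Z_i}\kappa_i.
\]
By Lemma \ref{LEMZ}(b) this intersection has at least one term, so it belongs to $\mathcal P$. The cells are the sets $e(h)|_\tau$ with $h\in G$, $\tau\in\mathcal P$, and $\tau\subseteq\tp(e(h))$. By \eqref{EQContent}, $hH_a=h'H_a$ if and only if $a\in\kappa_i$ for all $i\in\cont(h^{-1}h')$. So the type of $e(h)|_\tau\cap e(h')|_{\tau'}$ is the intersection of $\tau$, $\tau'$, and these $\kappa_i$, which belongs to $\mathcal P$. Thus we have a cover.

\emph{Acyclicity.} Let $|W|\le K$, and join two elements of $W$ if their cosets intersect. By Corollary \ref{CORCosets}(b) this graph is chordal. Hence its maximal cliques can be arranged in a tree so that the cliques containing any given vertex form a subtree \cite{Gavril}. For every cell $e$ the set $e\cap W$ is a clique. By Corollary \ref{CORCosets}(a), every maximal clique equals $e(h)\cap W$ for some $h$. Placing these cells $e(h)$ at the nodes gives the required tree.

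\emph{The Ramsey property.} For $\tau\in\mathcal P$ put $P_\tau=\{i\mid\tau\not\subseteq\kappa_i\}=\bigcup_{a\in\tau}P_a$. Since $\tau$ is one of the $\kappa_i$, the set $P_\tau$ is a proper subset of $[m]$ and determines $\tau$. Moreover, $\tau\subseteq\tp(e(h))$ if and only if $h\in Z_i$ for all $i\in P_\tau$.

Given a coloring $\chi$ of the cells, put $\chi_{P_\tau}(h)=\chi(e(h)|_\tau)$ if $\tau\subseteq\tp(e(h))$. In all other cases let $\chi_P(h)$ be one extra color. As $G_{[m]\setminus P_\tau}\subseteq H_a$ for $a\in\tau$, Lemma \ref{LEMChambers} applies. Put $e_\tau=e(h_{P_\tau})|_\tau$. If $\rho\subseteq\tau$, then $P_\rho\subseteq P_\tau$, and
\[
\chi(e_\tau|_\rho)=\chi_{P_\rho}(h_{P_\tau})=\chi_{P_\rho}(h_{P_\rho})=\chi(e_\rho).\qedhere
\]
\end{proof}

\subsection{The girth Ramsey theorem}\label{SUBGirth}

The following consequence is not used in the rest of the paper.

\begin{cor}
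Suppose $Q$ is a finite $d$-uniform hypergraph, $d\ge2$, and $c,K\in\mathbb N$. Then there is a finite $d$-uniform hypergraph $H$ such that
\begin{enumerate}
\item[(a)] every $c$-coloring of the edges of $H$ has a monochromatic induced copy of $Q$;
\item[(b)] every induced subhypergraph of $H$ on at most $K$ vertices has a tree decomposition in which each bag induces a copy of an induced subhypergraph of $Q$, and the intersection of two adjacent bags is an edge or has fewer than $d$ vertices.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume that $Q$ has more than $d$ vertices. Order them, and for each vertex $v$ introduce an operation $f_v(y_0,\dots,y_d)$. It returns $y_0$ if $\{y_0,\dots,y_d\}$ is an edge or has fewer than $d$ elements, and returns $v$ otherwise. The proper subuniverses of this ordered algebra $\mathbf C$ are the edges and the sets of size less than $d$. All edges are isomorphic as subalgebras.

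Take $\mathbf U$ from Theorem \ref{THMHN}, let $\mathcal P$ consist of all subuniverses of copies of $\mathbf C$ in $\mathbf U$, and take a $K$-acyclic Ramsey cover of $\mathcal P$. Let the edges of $H$ be the cells of size $d$. Each cell induces a copy of an induced subhypergraph of $Q$, and different cells share at most $d$ vertices. So the trees given by acyclicity prove (b), after we merge adjacent nodes with equal cells.

Given an edge coloring, extend it to all cells and choose the cells $e_\tau$. Give each $\tau$ the color of $e_\tau$. Some copy $\tau$ of $\mathbf C$ has all its edges in one color, and then so does $e_\tau$. By compactness, a finite induced subhypergraph of $H$ still satisfies (a).
\end{proof}

Let $d=2$, let $Q$ contain a cycle, and let $K$ be its girth. A shortest cycle of $H$ is induced and cannot be separated by a clique, so it lies in one bag. Hence $H$ has the same girth as $Q$, which is the girth Ramsey theorem for graphs \cite{RR}.

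\section{Characterization of bounded width}\label{SECWidth}

\subsection{Covers by ordered Boolean algebras}

An \emph{ordered Boolean algebra} is a finite Boolean algebra with $0\neq1$, in the signature $\{\wedge,\neg\}$, together with a linear order that extends its lattice order. Thus every object $(S,<)$ of $\Mord$ gives an ordered Boolean algebra $(2^S,<)$.

In this subsection we fix $n\in\mathbb N$ and an ordered algebra $\mathbf U$ in this signature that contains at least one ordered Boolean algebra. Let $\mathcal P$ consist of $\varnothing$ and all subalgebras of $\mathbf U$ that are ordered Boolean algebras with at most $n$ atoms. This family is closed under intersection. Put $N=|\bigcup\mathcal P|\ge2$.

In a cover of $\mathcal P$, every nonempty cell inherits the structure of an ordered Boolean algebra from its type. A nonempty intersection of two cells is a common subalgebra. A \emph{point} of a nonempty cell is a Boolean homomorphism to $\{0,1\}$, and the only point of $\varnothing$ is the empty map. We use two standard facts. Every point of a subalgebra extends to a point of the algebra. Every set of points is the set on which exactly one element of the algebra is true.

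Let $e_0,\dots,e_\ell$ be cells. Points $\omega_0$ of $e_0$ and $\omega_\ell$ of $e_\ell$ are \emph{linked} along this sequence if there are points $\omega_i$ of the intermediate cells such that $\omega_i$ and $\omega_{i+1}$ agree on $e_i\cap e_{i+1}$ for all $i$.

\begin{lem}\label{LEMPath}
Put $M=N^{N+1}$. In a cover of $\mathcal P$, every sequence of cells has a subsequence of at most $M$ cells, with the same first and last terms, such that points linked along the subsequence are linked along the whole sequence.
\end{lem}

\begin{proof}
Let the sequence be $e_0,\dots,e_\ell$ with $\ell\ge M$. It suffices to find $i$ and $j\ge i+2$ such that any points of $e_i$ and $e_j$ that agree on $e_i\cap\dots\cap e_j$ are linked along $e_i,\dots,e_j$. Then we can delete $e_{i+1},\dots,e_{j-1}$ and repeat.

Call $e_i\cap\dots\cap e_j$ the \emph{core} of the interval $[i,j]$. Cut $[0,M]$ into $N$ consecutive intervals of equal length, which share their endpoints. If one of them has a larger core than the whole interval, pass to it and cut again. Cores have at most $N$ elements, so this happens at most $N$ times. We end with an interval $[i,j]$ of length at least $N$, cut into $N$ pieces that all have the same core $\rho$ as $[i,j]$.

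If two consecutive cells in this interval are disjoint, then all points of $e_i$ and $e_j$ are linked. Otherwise fix a point $\omega$ of $e_i$. For $i\le t\le j$ let $b_t\in e_t$ be the element that is true exactly at the points linked to $\omega$ along $e_i,\dots,e_t$. Then $b_{t+1}$ is the least element of the subalgebra $e_t\cap e_{t+1}$ that lies above $b_t$ in the lattice order of $e_t$. So either $b_{t+1}=b_t$, or $\tp(b_t)<\tp(b_{t+1})$ in the linear order of $\mathbf U$.

The second case occurs at most $N-1$ times. Hence $b_t$ has a constant value $b$ on one of the $N$ pieces, and $b\in\rho$. Since $b$ belongs to all later cells of the interval, $b_j=b$. Some point of $e_j$ is linked to $\omega$, and it agrees with $\omega$ on $\rho$, so $\omega(b)=1$. Therefore every point of $e_j$ that agrees with $\omega$ on $\rho$ makes $b_j$ true, and so is linked to $\omega$.
\end{proof}

\begin{lem}\label{LEMStrategy}
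For every $k\in\mathbb N$ there is $K$ with the following property. For every $K$-acyclic cover $Y$ of $\mathcal P$ there is a nonempty family $\mathcal H$ of partial maps $Y\to\{0,1\}$, with domains of size at most $k$, such that
\begin{enumerate}
\item[(a)] $\mathcal H$ is closed under restriction and has the extension property;
\item[(b)] for every $f\in\mathcal H$ and every cell $e$, some point of $e$ agrees with $f$ on $e\cap\dom f$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $L=2kM$ and $K=k+2LN$. A set $\mathcal F$ of cells \emph{refutes} a partial map $f$ if no extension of $f$ to $Y$ restricts to a point on every cell of $\mathcal F$. Suppose $|\dom f|\le k$ and $f$ is refuted by a set $\mathcal F$ of at most $2L$ cells. We claim that $f$ is not empty and is refuted by at most $L$ cells.

The set $W=\dom f\cup\bigcup\mathcal F$ has at most $K$ elements. Take a tree with cells $e_u$ for it. A \emph{labeling} of a subtree assigns a point of $e_u$ to each of its nodes $u$, so that the points at adjacent nodes $u,v$ agree on $e_u\cap e_v$. Since points extend, every labeling of a subtree extends to the whole tree. For each $y\in\dom f$ \emph{mark} one node $u_y$ whose cell contains $y$. Call a labeling \emph{good} if the point at $u_y$ sends $y$ to $f(y)$ for every $y\in\dom f$.

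A labeling of the whole tree defines a map on $W$, because the nodes containing an element of $W$ form a subtree. Each $e\in\mathcal F$ is contained in some $e_u$, so this map restricts to a point of $e$. Hence the tree has no good labeling. It follows that $f$ is not empty, and that the smallest subtree $T_0$ containing the marked nodes has no good labeling.

All leaves of $T_0$ are marked. So it has fewer than $2k$ \emph{special} nodes, that is, nodes that are marked or have degree at least three. They cut $T_0$ into fewer than $2k$ paths. Select at most $M$ cells on each path by Lemma \ref{LEMPath}, or select the only cell if $T_0$ has one node. This gives at most $L$ cells, including those at all special nodes. Suppose an extension of $f$ restricts to a point on each selected cell. Then its points at the two ends of each path are linked along the selected cells, and hence along the whole path. This yields a good labeling of $T_0$, which is impossible. The claim is proved.

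Let $\mathcal H$ consist of the partial maps with domain of size at most $k$ that are not refuted by any set of at most $L$ cells. It contains the empty map, is closed under restriction, and satisfies (b). Let $f\in\mathcal H$, $|\dom f|<k$, and $y\notin\dom f$. If neither extension of $f$ to $y$ were in $\mathcal H$, then the union of the two refuting sets would refute $f$. By the claim, $f$ would not be in $\mathcal H$. This proves the extension property.
\end{proof}

\subsection{Main result}

\begin{lem}\label{LEMKey}
Suppose $(\mathbb A,\mathbb B)$ has width $k$. Then $\Ford(\mathbb A)\to\mathbb B$.
\end{lem}

\begin{proof}
Let $n$ be the maximum of $|A|$ and the sizes of the relations of $\mathbb A$, and put $c=(|B|+1)^{2^{n|A|}}$. Let $\mathbf C$ be an ordered algebra containing a copy of every ordered Boolean algebra with at most $n$ atoms. For instance, take their disjoint union and complete the operations and the order arbitrarily. Choose $\mathbf U$ for $\mathbf C$ and $c$ by Theorem \ref{THMHN}, and define $\mathcal P$ as in the previous subsection. Choose $K$ by Lemma \ref{LEMStrategy} for the parameter $k|A|$. Let $Y$ be a $K$-acyclic Ramsey cover of $\mathcal P$, and let $\mathcal H$ be the family given by that lemma.

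\emph{The instance.} A \emph{partition} of a Boolean algebra is a tuple $p=(p_a)_{a\in A}$ of pairwise disjoint elements, possibly zero, with join $1$. For a point $\omega$ let $p(\omega)$ be the unique $a$ with $\omega(p_a)=1$. Call a tuple $(p^1,\dots,p^\ell)$ of partitions of one algebra an \emph{$R$-tuple} if $(p^1(\omega),\dots,p^\ell(\omega))\in R^{\mathbb A}$ for all points $\omega$. Let $X\subseteq Y^A$ be the set of all partitions of nonempty cells, and let $R^{\mathbb X}$ be the set of all $R$-tuples of nonempty cells.

Take $f\in\mathcal H$ and at most $k$ variables of $\mathbb X$ whose entries all lie in $\dom f$. By Lemma \ref{LEMStrategy}(b), each of these variables $p$ has a unique $a$ with $f(p_a)=1$, and sending $p$ to this $a$ is a partial homomorphism to $\mathbb A$. By Lemma \ref{LEMStrategy}(a), these partial homomorphisms form a $k$-strategy on $\mathbb X$. So every finite substructure of $\mathbb X$ maps to $\mathbb B$. Since $B$ is finite, compactness gives a homomorphism $\varphi\colon\mathbb X\to\mathbb B$.

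\emph{Descending to $\mathbf U$.} Number the elements of each cell in increasing order. Then the restriction of $\varphi$ to the partitions of a cell becomes a partial map $[2^n]^A\to B$. Use it as the color of the cell. There are at most $c$ colors. Choose the cells $e_\tau$ by the Ramsey property. For a partition $p$ of a nonempty $\tau\in\mathcal P$, let $\varphi_\tau(p)$ be the value of $\varphi$ at the corresponding partition of $e_\tau$. Then
\begin{enumerate}
\item[(i)] $\varphi_\tau$ sends the $R$-tuples of $\tau$ into $R^{\mathbb B}$;
\item[(ii)] if $\rho\subseteq\tau$ and $p$ is a partition of $\rho$, then $\varphi_\tau(p)=\varphi_\rho(p)$.
\end{enumerate}
Give each $\tau$ the color of $e_\tau$, and color the other subalgebras of $\mathbf U$ arbitrarily. By the choice of $\mathbf U$ there is a copy $\mathbf C'$ of $\mathbf C$ such that
\begin{enumerate}
\item[(iii)] if $\iota\colon\tau\to\tau'$ is an isomorphism between members of $\mathcal P$ inside $\mathbf C'$, then $\varphi_{\tau'}(\iota(p))=\varphi_\tau(p)$ for all partitions $p$ of $\tau$.
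\end{enumerate}

\emph{The homomorphism.} For $(S,<)\in\Mord^{(A)}$ take an isomorphism $\iota$ from $(2^S,<)$ onto some $\tau$ inside $\mathbf C'$, and put
\[
\psi(S,<)=\varphi_\tau\bigl((\iota(\{a\}\cap S))_{a\in A}\bigr).
\]
By (iii), this does not depend on $\iota$.

Let $o=(S,<)\in\Mord^{(R^{\mathbb A})}$, where $R$ has arity $\ell$. Identify $(2^S,<)$ with some $\tau$ inside $\mathbf C'$. The partitions $p^i=(\pi_i^{-1}(a)\cap S)_{a\in A}$ form an $R$-tuple of $\tau$. By the definition of a minor, the map $U\mapsto\pi_i^{-1}(U)\cap S$ is an isomorphism from the ordered Boolean algebra of $o^{\pi_i}$ onto a subalgebra $\rho_i$ of $\tau$. Hence, by (ii),
\[
\psi(o^{\pi_i})=\varphi_{\rho_i}(p^i)=\varphi_\tau(p^i).
\]
By (i), $(\psi(o^{\pi_1}),\dots,\psi(o^{\pi_\ell}))\in R^{\mathbb B}$. So $\psi$ is a homomorphism $\Ford(\mathbb A)\to\mathbb B$.
\end{proof}

\begin{MainAgain}
For every PCSP template $(\mathbb A,\mathbb B)$ the following are equivalent:
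\begin{enumerate}
\item[(1)] $(\mathbb A,\mathbb B)$ has bounded width;
\item[(2)] $\SAC$ solves $\PCSP(\mathbb A,\mathbb B)$;
\item[(3)] every instance with a cycle-consistent reduction maps to $\mathbb B$;
\item[(4)] there is a minion homomorphism $\Mord\to\Pol(\mathbb A,\mathbb B)$;
\item[(5)] $\Pol(\mathbb A,\mathbb B)$ contains palette totally symmetric functions for all numbers and sizes of blocks.
\end{enumerate}
\end{MainAgain}

\begin{proof}
By Lemma \ref{LEMFree}, condition (4) says that $\Ford(\mathbb A)\to\mathbb B$. So (1)$\Rightarrow$(4) is Lemma \ref{LEMKey}, and (4)$\Rightarrow$(3) follows from Lemma \ref{LEMToFree}. Lemma \ref{LEMCompare}(a) gives (3)$\Rightarrow$(2), and Lemma \ref{LEMCompare}(b) gives (2)$\Rightarrow$(1). Finally, (2)$\Leftrightarrow$(5) is Theorem \ref{THMZhuk}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{CORDecidable} and \ref{CORRobust}]
The structure $\Ford(\mathbb A)$ is finite and can be computed from $\mathbb A$, so we can test whether it maps to $\mathbb B$. Suppose it does. Condition (3) and Lemma \ref{LEMCompare}(a) give width $\max(3,r)$. To find a solution, run $\SAC$, apply Lemma \ref{LEMToFree} to the resulting reduction, and compose with a fixed homomorphism $\Ford(\mathbb A)\to\mathbb B$. The robust algorithm is given by Lemma \ref{LEMRobust}.
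\end{proof}

\subsection{Conclusions}

The finiteness of $\mathbb B$ cannot be dropped from Theorem \ref{THMMain}. Section 6 of \cite{Zhuk} contains a pair with $\mathbb A$ finite and $\mathbb B$ infinite that is solved by constraint-singleton arc-consistency, and so has bounded width, but is not solved by $\SAC$.

Our proof uses compactness and gives no useful bound on the size of the instances that fool $k$-consistency. In particular, it does not extend the linear lower bounds of \cite{AD,CZ} to all templates of unbounded width.

\begin{question}
Suppose $\PCSP(\mathbb A,\mathbb B)$ is solved by $o(n)$-consistency on instances with $n$ variables. Does it have bounded width?
\end{question}

Higher levels of AIP solve problems that even singleton BLP+AIP does not \cite{Zhuk,BHZ}, so no such collapse holds for that hierarchy. For linear programming we do not know the answer, since Lemma \ref{LEMStrategy} produces consistent sets of partial solutions but no consistent distributions on them.

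\begin{question}
Is every PCSP over a finite template that is solved by some level of the Sherali--Adams hierarchy also solved by singleton BLP?
\end{question}

\end{document}
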